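\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\re}{Re}
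\DeclareMathOperator{\tr}{tr}

\title{Moduli spaces of curves with point counts of bounded complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any finite field, only finitely many moduli spaces $\M_{g,n}$ of positive genus have point counts that are polynomials in a bounded number of exponential functions. The main step is a non-cancellation theorem. For all but finitely many $(g,n)$ with $g\geq h$, every Frobenius eigenvalue on $H^*(\Mb_{h,m})$ lies in the group generated by $q$ and the eigenvalues that survive in the point count of $\M_{g,n}$ over $\F_q$. It also follows that elliptic modular forms suffice to count points on only finitely many $\M_{g,n}$ with $g\geq 2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $2g-2+n>0$, write $N_{g,n}(q)$ for the number of points of $\M_{g,n}$ over the field with $q$ elements. Canning, Larson, Payne, and Willwacher showed that $N_{g,0}$ is a polynomial in $q$ exactly when $g\leq 8$ \cite[Theorem~1.1]{CLPW}. Payne and Willwacher have since proved the conjectured extension to marked points: $N_{g,n}$ is a polynomial exactly when $g=0$ or $3g+2n\leq 24$ \cite[Theorem~1.1]{PW26}.

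A point count that is not polynomial may still have a simple formula. For example, $N_{1,11}(p)$ is a polynomial in $p$ and Ramanujan's $\tau(p)$. The arguments of \cite{CLPW,PW26} detect only the cusp forms of weights $12$ and $16$, and they leave open whether finitely many such functions are enough to count curves of every genus. Our first theorem shows that they are not. This holds in every characteristic, even if the functions are chosen afresh for each $(g,n)$ and an error term is allowed.

\begin{thm}\label{thm:main}
Fix a prime power $q$, an integer $r\geq1$, and a real number $\kappa$. There are only finitely many pairs $(g,n)$ with $g\geq 1$ for which one can find $\beta_1,\dots,\beta_r\in\CC^*$ and a polynomial $f\in\CC[x_1,\dots,x_r]$ such that
\[
N_{g,n}(q^s)=f(\beta_1^s,\dots,\beta_r^s)+O(q^{\kappa s})\qquad\text{as }s\to\infty.
\]
\end{thm}

\noindent Polynomial point counts are the case $r=1$ and $\beta_1=q$, with no error term. More generally, given finitely many varieties over $\F_q$, only finitely many $N_{g,n}$ with $g\geq1$ are polynomials in their point counts. The theorem is new already for $n=0$.

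\subsection{The eigenvalues that survive in the point count}
By the trace formula,
\[
N_{g,n}(q^s)=\sum_\alpha c_\alpha\,\alpha^s,
\]
where $\alpha$ runs over the eigenvalues of Frobenius on $H^*_c(\M_{g,n})$ and $c_\alpha$ is the alternating sum of the multiplicities of $\alpha$. We say that $\alpha$ \emph{survives} in $N_{g,n}$ if $c_\alpha\neq0$. Let $\Gamma_{g,n}(q)\subset\CC^*$ be the group generated by $q$ and the surviving eigenvalues. Theorem~\ref{thm:main} amounts to saying that the rank of this group tends to infinity with $g+n$. The difficulty is cancellation between even and odd degrees, in cohomology groups that are almost entirely unknown. Our second theorem shows that, in the limit, cancellation does not shrink the group at all.

\begin{thm}\label{thm:universal}
For each stable pair $(h,m)$ there is a constant $C$ with the following property. Let $g\geq h$ and $g+n\geq C$, and let $q$ be any prime power. Then every eigenvalue of Frobenius on $H^*(\Mb_{h,m})$ lies in $\Gamma_{g,n}(q)$. More precisely, it is a product of at most $C$ factors $\alpha^{\pm1}$, where each $\alpha$ is either $q$ or an eigenvalue of weight at most $C$ that survives in $N_{g,n}$.
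\end{thm}

\noindent Conversely, $\Gamma_{g,n}(q)$ is always contained in the group generated by the eigenvalues of the spaces $\Mb_{h,m}$ with $h\leq g$, by the weight spectral sequence. So the theorem determines the limit of $\Gamma_{g,n}(q)$, both as $n\to\infty$ with $g$ fixed and as $g\to\infty$ with $n$ arbitrary. In particular, each $N_{h,m}(q^s)$ is a Laurent polynomial in $q^s$ and the exponentials that make up $N_{g,0}(q^s)$, once $g$ is large.

To deduce Theorem~\ref{thm:main} we need many independent eigenvalues in each characteristic. Genus one provides them. A \emph{Hecke root} at $p$ of modular weight $k$ is a root of $X^2-a_pX+p^{k-1}$, where $a_p$ is an eigenvalue of $T_p$ on cusp forms of level one and weight $k$. Hecke roots are Frobenius eigenvalues on $H^{k-1}(\Mb_{1,k-1})$; see \cite{CF}.

\begin{prop}\label{prop:hecke}
For every prime $p$, the Hecke roots at $p$ generate a group of infinite rank.
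\end{prop}

\subsection{Formulas in terms of modular forms}
For every $n$, the number $N_{1,n}(p)$ is a polynomial in $p$ and Hecke eigenvalues of elliptic modular forms. The uniformity in $q$ of Theorem~\ref{thm:universal} shows that this almost never happens in higher genus.

\begin{cor}\label{cor:modular}
There are only finitely many $(g,n)$ with $g\geq2$ for which one can find elliptic newforms $f_1,\dots,f_r$, of any number, weights, and levels, and a polynomial $f$, such that $N_{g,n}(p)=f(p,a_p(f_1),\dots,a_p(f_r))$ for all but finitely many primes $p$.
\end{cor}

\subsection{The method and earlier work}
The Euler characteristics in weight $11$ and in Hodge type $(15,0)$ have explicit generating functions, and \cite{CLPW,PW26} proceed by estimating their coefficients. No such description is available in higher weight. We work instead with a generating function $\cF$ for all weights at once, whose input is the unknown cohomology of local systems on $\M_h$. We show that its large genus asymptotics are governed by its own monodromy in the variable that counts marked points (Lemma~\ref{lem:stokes}). We then argue with a smallest eigenvalue that is missing from $\Gamma_{g,n}(q)$. Minimality forces enough positivity to rule out cancellation.

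Several ingredients come from earlier work. The generating function rests on formulas of Getzler and Kapranov \cite{GK} and Getzler \cite{Getzler}. Its weight zero part is a product found by Songhafouo Tsopm\'en\'e and Turchin \cite{ST}, which Payne and Willwacher applied to moduli of curves; see \cite[Section~3]{PW26}. Our way of separating the first factor of this product follows \cite{PW26}. The calculus of factorially divergent series is that of Borinsky \cite{Borinsky}. Payne and Willwacher observed that the leading term of a single Euler characteristic vanishes at certain ratios $n/g$, and they overcame this by using two Euler characteristics together \cite{PW26}. We use the Tate twists of one eigenvalue for the same purpose, much as \cite{CLPW} uses weight $13$ where weight $11$ fails.

\begin{rem}
Our proofs need no computer calculation, but they give no explicit bound on the exceptional pairs. For polynomial point counts, the exact list is the one in \cite{CLPW,PW26}.
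\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts about Frobenius eigenvalues, and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:modular} from Theorem~\ref{thm:universal} and Proposition~\ref{prop:hecke}. Section~\ref{sec:gf} constructs the generating function and studies its coefficients. Theorem~\ref{thm:universal} is proved in Section~\ref{sec:proof}. Proposition~\ref{prop:hecke} is proved in Section~\ref{sec:hecke}, which is independent of the rest.

\section{Preliminaries on Frobenius eigenvalues}\label{sec:prelim}

Cohomology means $\ell$-adic cohomology over $\overline\F_q$, and we identify $\overline\Q_\ell$ with $\CC$. Since $\Mb_{h,m}$ is a normal crossings compactification over $\Z$, the groups below agree with those in characteristic zero. By Deligne, their Frobenius eigenvalues are $q$-Weil numbers. An eigenvalue has \emph{weight} $k$ if its absolute value is $q^{k/2}$.

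\subsection{Local systems}
Put $\cB_1=\M_{1,1}$, and $\cB_h=\M_h$ for $h\geq2$. Let $\sV$ be the local system on $\cB_h$ given by the first cohomology of the universal curve, and define the graded vector space
\[
H_{h,j}=H^*\big(\cB_h,(\sV[-1]\oplus\Q_\ell(-1)[-2])^{\otimes j}\big).
\]
The cohomology of the $j$th fiber power of the universal curve is a direct sum of $H_{h,j}$ and copies of $H_{h,i}$ for $i<j$. The weights on $H^i(\cB_h,\sV^{\otimes j})$ are at least $i+j$. For fixed $i,j$ and large $h$, this group is independent of $h$ as a representation of $\mathbb S_j$, and its eigenvalues are powers of $q$ \cite{Looijenga,MW}. We refer to this as \emph{stability}.

By a \emph{product of genus at most $h$} we mean a space $\prod_v\Mb_{h_v,m_v}$ with every $h_v\leq h$.

\begin{lem}\label{lem:weights}
Let $h\geq1$.
\begin{enumerate}
\item An eigenvalue of weight $k$ in degree $k-e$ of $H_{h,j}$ is $q^e$ times an eigenvalue on $H^{k-2e}$ of a product of genus at most $h$, and of genus at most $h-1$ if $e>0$. The product belongs to a finite list depending only on $(h,j)$.
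\item An eigenvalue on $H^k(\Mb_{h,m})$ is either an eigenvalue on some $H_{h,j}$, or $q$ times an eigenvalue on $H^{k-2}$ of a product of genus at most $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The moduli space of curves with rational tails maps properly onto the fiber power, so its cohomology contains $H_{h,j}$. Its complement in the space of stable curves is a normal crossings divisor, parametrizing curves with no component of geometric genus $h$. The weight spectral sequence now gives (1). For (2), the cokernel of the Gysin map from the boundary to $H^k(\Mb_{h,m})$ is $W_kH^k(\M_{h,m})$. This is a quotient of the weight $k$ part of $H^k$ of a fiber power, because $\M_{h,m}$ is open in that fiber power.
\end{proof}

In genus zero, all eigenvalues are powers of $q$ \cite{Keel}. By (2), stability, and induction on $k$, the groups $H^k(\Mb_{h,m})$ for all $h$ and $m$ together have only finitely many eigenvalues, when $k$ and $q$ are fixed. By the weight spectral sequence, the same holds for the eigenvalues of weight $k$ on all the groups $H^*_c(\M_{g,n})$.

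\subsection{Proof that Theorem~\ref{thm:main} follows from Theorem~\ref{thm:universal} and Proposition~\ref{prop:hecke}}
Let $r_0$ be the rank of the group generated by $q$ and all eigenvalues of weight at most $2\kappa$ on all $H^*_c(\M_{g,n})$. We have just seen that $r_0$ is finite.

If a finite sum $\sum b_\gamma\gamma^s$ is $O(q^{\kappa s})$, then $b_\gamma=0$ whenever $|\gamma|>q^\kappa$. To see this, divide by $\gamma^s$ for a largest $\gamma$ and average over $s$, as in \cite[Lemma~2.5]{CLPW}. So if $N_{g,n}$ has the form in Theorem~\ref{thm:main}, every surviving eigenvalue of weight greater than $2\kappa$ is a monomial in the $\beta_i$. Hence $\Gamma_{g,n}(q)$ has rank at most $r+r_0$.

By Proposition~\ref{prop:hecke}, the eigenvalues over $\F_q$ of finitely many spaces $\Mb_{1,m}$ generate a group of larger rank. By Theorem~\ref{thm:universal}, this group lies in $\Gamma_{g,n}(q)$ for all but finitely many $(g,n)$ with $g\geq1$. \qed

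\subsection{Proof that Corollary~\ref{cor:modular} follows from Theorem~\ref{thm:universal}}
The argument is modeled on Serre's theory of Frobenius tori. Let $\rho$ be the four-dimensional Galois representation of the level one Siegel cusp form of type $\mathrm{Sym}^6\otimes\det^8$. For almost every $\ell$, the Zariski closure of its image contains $\mathrm{Sp}_4$ \cite{Tayou}. Fix such an $\ell$. By \cite[Theorem~2.1]{Petersen}, $\rho$ is a constituent of $H^3_c(\mathcal A_2,\sV_{11,5})$. The complement of $\M_2$ in $\mathcal A_2$ is the symmetric square of $\mathcal A_1$. Its cohomology is built from elliptic modular forms, so does not contain $\rho$. By duality, a Tate twist of $\rho$ is therefore a constituent of $H_{2,16}$.

Let $g\geq2$ and let $g+n$ be large. By Lemma~\ref{lem:weights}(1) and Theorem~\ref{thm:universal}, for each $p\neq\ell$ the Frobenius eigenvalues of $\rho$ are words of bounded length in $p$ and the eigenvalues that survive in $N_{g,n}$.

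Suppose $N_{g,n}(p)$ has the form in the corollary. Consider the direct sum of $\rho$, the cyclotomic character, the representations of the $f_i$, and the semisimplification of $H^*_c(\M_{g,n})$. Let $G$ be the Zariski closure of its image, and let $T$ be a maximal torus of the reductive group $G^\circ$. There is an almost simple normal subgroup $G'\subset G^\circ$ that $\rho$ maps onto $\mathrm{Sp}_4$. It acts trivially on all representations of dimension at most two. By Chebotarev's theorem, the formula for $N_{g,n}(p)$ is an identity of virtual characters of $G$. So every character of $T$ with nonzero virtual multiplicity in $H^*_c(\M_{g,n})$ is trivial on $T\cap G'$.

Fix a weight $\chi_0$ of $\rho$; it is nontrivial on $T\cap G'$. Suppose a Frobenius element lies in $G^\circ$ and has semisimple part conjugate to $\tau\in T$. Then $\chi_0(\tau)=\chi(\tau)$ for some $\chi$ in a fixed finite set of characters trivial on $T\cap G'$. This confines the Frobenius elements in $G^\circ$ to a proper closed subset, contradicting Chebotarev's theorem. \qed

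\section{The generating function in all weights}\label{sec:gf}

\subsection{Notation}
We regard the Euler characteristics $e(X)$ and $e_c(X)$ of $H^*(X)$ and $H^*_c(X)$ as formal linear combinations of eigenvalues, and allow infinite sums that are finite in each weight. We write $\sL$ for the eigenvalue $q$, and $[\alpha]$ for the coefficient of $\alpha$. A superscript $+$ denotes the part of positive weight. Representations of symmetric groups are recorded by their characteristics in the power sums $p_\ell$. The Adams operation $\psi_d$ sends $\alpha$, $u$, $p_\ell$ to $\alpha^d$, $u^d$, $p_{d\ell}$, and $\Exp=\exp\sum_{d\geq1}\psi_d/d$. With $\mu$ the M\"obius function, we put
\[
y_\ell=\sum_{j\geq1}\frac{p_{j\ell}}j,\qquad\text{so that}\qquad p_\ell=\sum_{j\geq1}\frac{\mu(j)}j\,y_{j\ell}.
\]

Let $\sN=1-\sV+\sL$. For a power series $\phi$ in $\sL$ and the $\psi_d\sV$, define
\[
\int_0\phi=\frac{\phi|_{\sV=0}}{1-\sL^2},\qquad \int_1\phi=e(\cB_1,\phi/\sN),\qquad \int_h\phi=e(\cB_h,\phi)\quad(h\geq2).
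\]
Getzler's formula for configuration spaces \cite{Getzler}, together with Poincar\'e duality, says that the equivariant Euler characteristic $e(\M_{h,m})$, for stable $(h,m)$, is the part of degree $m$ of
\[
K_h=\int_h\ \prod_{\ell\geq1}(1+\sL^\ell p_\ell)^{\sN_\ell},\qquad \sN_\ell=\frac1\ell\sum_{d\mid\ell}\mu(\ell/d)\,\psi_d(\sN/\sL).
\]
Now $\sL^\ell\sN_\ell$ is $1/\ell$ plus terms of weight at least $\ell$. Hence the weight zero part of $K_h$ is $e^{y_1}$, and its part of any given weight is $e^{y_1}$ times a polynomial in the $p_\ell$. By stability, this polynomial is independent of $h$ for large $h$. The first terms in low genus are
\begin{equation}\label{eq:lowgenus}
K_0=\frac1{1-\sL^2}+\frac{p_1}{1-\sL}+\frac{p_1^2}{2(1-\sL)}+\frac{p_2}{2(1+\sL)}+\cdots,\qquad K_1=\int_11+p_1+\cdots.
\end{equation}
We will also need
\[
F_h(\eta)=\int_he^{\eta(\sL-\sV)},\qquad P_{h,\alpha}=[\alpha]F_h\in\Q[\eta].
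\]
The degree of $P_{h,\alpha}$ is at most the weight of $\alpha$. Note that
\begin{equation}\label{eq:KF}
K_h=e^\eta F_h(\eta)\qquad\text{when } p_1=(e^{\sL\eta}-1)/\sL\text{ and }p_2=p_3=\dots=0.
\end{equation}

\subsection{A formula for the generating function}
Let $\mathbf e$, $\mathbf e_c$, and $\overline{\mathbf e}$ be the sums, over stable $(h,m)$, of $u^{h-1}$ times the equivariant Euler characteristics $e(\M_{h,m})$, $e_c(\M_{h,m})$, and $e(\Mb_{h,m})$. Put
\[
\nabla(u)=\sum_{\ell\geq1}u^\ell\Big(\frac\ell2\frac{\partial^2}{\partial p_\ell^2}+\frac{\partial}{\partial p_{2\ell}}\Big).
\]
The stratification by dual graphs gives $\Exp\overline{\mathbf e}=e^{\nabla(u)}\Exp\mathbf e_c$ \cite[Theorem~8.13]{GK}. The Poincar\'e dual identity is $\Exp\overline{\mathbf e}=e^{\nabla(\sL u)}\Exp\mathbf e$. Therefore
\begin{equation}\label{eq:GK}
\Exp\mathbf e_c=e^{\nabla(\sL u)-\nabla(u)}\Exp\mathbf e.
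\end{equation}
These series converge in the grading where $u$ and $p_\ell$ have degrees $2$ and $\ell$. The weight zero part of $\mathbf e$ is
\[
\mathbf e^0=\frac{e^{y_1}}{u(1-u)}-\frac1u\Big(1+p_1+\frac{p_1^2+p_2}2\Big)-1.
\]
We define a formal expectation, with values in series in $u$ and $x$, by
\[
\langle\phi\rangle=\frac{e^{-\nabla(u)}(\phi\,\Exp\mathbf e^0)}{e^{-\nabla(u)}\Exp\mathbf e^0}\bigg|_{p_1=x,\ p_2=p_3=\dots=0}.
\]
Let $G_0=u^{-1}\big(K_0^+-\frac{\sL}{1-\sL}p_1\big)$, and let $G_h=u^{h-1}K_h^+$ for $h\geq1$. Put
\[
Q_{0,1}=G_0-\frac{\sL xp_1}{u(1-\sL)},\qquad Q_{h,1}=G_h\ \ (h\geq1),\qquad Q_{h,d}=\frac1d\psi_d\big(G_h-G_h|_{p=0}\big)\ \ (d\geq2).
\]
Finally, set $Q=\sum_{h,d}Q_{h,d}$ and
\[
\cF=\log\langle e^Q\rangle.
\]

\begin{prop}\label{prop:gf}
For $g,n\geq1$ we have $n!\,[u^{g-1}x^n]\cF=e_c(\M_{g,n})^+$. For $g\geq2$ we have
\[
[u^{g-1}x^0]\cF=e_c(\M_g)^++\sum_{\substack{d(h-1)=g-1\\ d\geq2}}\frac1d\psi_d\big(e_c(\M_h)-e(\M_h)\big)^+.
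\]
\end{prop}

\begin{proof}
Applying the operator in \eqref{eq:GK}, and then setting $p_1=x$ and $p_\ell=0$ for $\ell\geq2$, is a formal Gaussian expectation. The $p_\ell$ are independent, with variances $\ell u^\ell(\sL^\ell-1)$. The mean of $p_1$ is $x$, the mean of $p_{2\ell}$ is $u^\ell(\sL^\ell-1)$, and the other means vanish. The density is proportional to
\begin{equation}\label{eq:density}
\exp\Big(\frac{x^2-2xp_1}{2u(1-\sL)}\Big)\Exp\Big(\frac{p_1^2}{2u(1-\sL)}+\frac{p_2}{2u(1+\sL)}\Big).
\end{equation}
The ratio of \eqref{eq:density} to its value at $\sL=0$ is, in each weight, a polynomial in $x$, $u^{-1}$, and the $p_\ell$. The ratio of the normalizing constants is a power series in $\sL$ alone. So we may compute the expectation by inserting these ratios into the expectation for $\sL=0$. By \eqref{eq:lowgenus}, the insertion supplies the terms of degree two in $K_0^+$, which are absent from $\mathbf e$.

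The positive weight part of the logarithm of the right side of \eqref{eq:GK} therefore specializes to
\[
\cF+\sum_{d,h\geq2}\frac1d\psi_d\big(u^{h-1}e(\M_h)^+\big),
\]
up to terms in $u^{-1}$ and in $u^0x^0$. The logarithm of the left side specializes to
\[
\sum_{g,n}u^{g-1}\frac{x^n}{n!}e_c(\M_{g,n})+\sum_{d,h\geq2}\frac1d\psi_d\big(u^{h-1}e_c(\M_h)\big).\qedhere
\]
\end{proof}

\subsection{Moments}
From now on we use the variables
\[
z=1+x,\qquad\eta=\log z,\qquad v=u/z,\qquad\text{and the constant }\xi=2\pi\sqrt{-1}.
\]
With $B_r(W)$ the Bernoulli polynomials, let
\begin{equation}\label{eq:Ups}
\Upsilon(W,v)=\exp\Big(-\sum_{r\geq1}\frac{B_{r+1}(W)-B_{r+1}(0)}{r(r+1)}v^r\Big).
\end{equation}
For an integer $W\geq0$, this is $\prod_{0\leq i<W}(1-iv)$. Put
\[
\lambda_\ell=\ell u^\ell(1-u^\ell),\qquad E_\ell=\frac1\ell\sum_{d\mid\ell}\mu(\ell/d)u^{-d}+\frac{\mu(\ell)x}{\ell u}.
\]
The following is a form of the product formula of \cite{ST}.

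\begin{lem}\label{lem:moments}
We have $\big\langle\exp\sum_\ell W_\ell y_\ell\big\rangle=\prod_\ell(\lambda_\ell E_\ell)^{W_\ell}\,\Upsilon(W_\ell,1/E_\ell)$.
\end{lem}

\begin{proof}
The product of $\Exp\mathbf e^0$ and the density \eqref{eq:density} at $\sL=0$ is formally proportional to $\exp\sum_\ell(e^{y_\ell}/\lambda_\ell-E_\ell y_\ell)$. Each $\partial/\partial y_\ell$ is a finite linear combination of the $\partial/\partial p_d$, so Gaussian integration by parts gives
\[
\big\langle\partial\phi/\partial y_\ell+(e^{y_\ell}/\lambda_\ell-E_\ell)\phi\big\rangle=0.
\]
Thus raising $W_\ell$ by one multiplies both sides of the formula by $\lambda_\ell(E_\ell-W_\ell)$. This proves it for finitely supported nonnegative integers $W_\ell$. That suffices, because each coefficient of either side is a polynomial in finitely many $W_\ell$.
\end{proof}

The factor with $\ell=1$ is $(1-u)^{W_1}z^{W_1}\Upsilon(W_1,v)$. Define $\theta$ by
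\[
y_1=\eta+\log(1-u)+\theta.
\]
Then $\theta,y_2,y_3,\dots$ are independent for $\langle\cdot\rangle$, and $\langle e^{W\theta}\rangle=\Upsilon(W,v)$. We expand $Q$ as a power series in these variables, with coefficients that are combinations of monomials $v^jz^m\eta^b\alpha$. A monomial is \emph{random} if it involves one of $\theta,y_2,y_3,\dots$. We give each monomial a \emph{degree} and an \emph{order}, both additive, as follows:
\[
\begin{array}{c|cccccc}
&v&z&\eta&\alpha\text{ of weight }k&\theta&y_\ell\ (\ell\geq2)\\\hline
\text{degree}&1&0&0&k/2&1/2&\ell/2\\
\text{order}&0&1&0&0&0&\ell/2
\end{array}
\]

\begin{lem}\label{lem:degree}
The expectation lowers neither degree nor order. Moreover:
\begin{enumerate}
\item The weight $k$ part of $Q_{h,1}$ has order at least $h$ and degree at least $h-1+k/2$. Its random monomials have degree at least $h-1/2+k/2$.
\item For $d\geq2$, the series $Q_{h,d}$ does not involve $\theta$. Its order is at least $0$ if $h=0$, and at least $h+1$ if $h\geq1$. The degree of each of its monomials is the order plus half the weight.
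\item The terms of $Q$ of degree less than $1$ are $-\sL\eta^2(1+\theta)/2v$, together with any non-random terms of weight one in $Q_{1,1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:Ups} and Lemma~\ref{lem:moments}, the $i$th cumulant of $\theta$ is divisible by $v^{\max(1,i-1)}$. For $\ell\geq2$, the first cumulant of $y_\ell$ is $O(u^{\ell/2})$ and the $i$th is $O(u^{\ell(i-1)})$, with coefficients polynomial in $z$. This gives the first assertion.

Part (1) follows from $u^{h-1}e^{y_1}=v^{h-1}z^h(1-u)e^\theta$, and from the fact that the remaining term of $Q_{0,1}$ is $-\sL p_1/v(1-\sL)$. For (2), a term of $G_h$ with $m$ marked points contributes order at least $d(h-1+m/2)$. Here $m\geq1$, and $m\geq2$ when $h\leq1$, by \eqref{eq:lowgenus}. For (3), the weight two part of $Q_{0,1}$ is
\[
\frac{\sL}v\Big((1-u)e^\theta\big(p_1-\tfrac12p_1^2-\tfrac12p_2\big)-p_1\Big),
\]
and $p_1=\eta+\theta$ up to terms of degree at least one.
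\end{proof}

\subsection{Growth of the coefficients}
Call a series $A=\sum_{j\geq-C}u^jA_j(z)$ \emph{small} if, for some constant $C$, each $A_j$ is a real polynomial of degree at most $j+C$, with coefficients $O(C^jj^{j/2})$ as $j\to\infty$. Small series form a ring. Let $\cD$ be the $\Q[v]$-algebra generated by the series $\partial_W^i\Upsilon(W,v)$, for integers $i,W\geq0$.

\begin{lem}\label{lem:shape}
Let $\phi$ be a polynomial in $y_1$, the $p_d$, and the $e^{y_d}$, with small coefficients. Then $\langle\phi\rangle$ is a finite sum of products $\eta^bA(u,z)D(v)$, with $A$ small and $D\in\cD$. The same holds for each $[\alpha]\cF$.
\end{lem}

\begin{proof}
The expectation of a monomial is a derivative of the product in Lemma~\ref{lem:moments}. It is taken at nonnegative integers $W_\ell$, in directions whose components are bounded. By the Leibniz rule and Cauchy's estimate, it suffices to show that the product over $\ell\geq2$ is small, uniformly for bounded complex $W_\ell$.

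For $\ell\geq2$, the expression $\ell u^\ell E_\ell$ is a polynomial in $u$ and $uz$, which gives the bound on degrees. For $|z|\leq1$ and $|u|\leq1/10$, we have $|\ell u^\ell E_\ell-1|\leq2|u|^{\ell/2}$. So the product of the $(\lambda_\ell E_\ell)^{W_\ell}$ converges there, and $E_\ell^{-r}$ is $(\ell u^\ell)^r$ times a function bounded by $2^r$. By \eqref{eq:Ups}, $|[v^r]\Upsilon(W,v)|\leq C^rr!$. The coefficient of $u^j$ is therefore a sum over at most $C^j$ sequences $(r_\ell)_{\ell\geq2}$ with $\sum\ell r_\ell\leq j$, of terms bounded by $C^j\prod(\ell r_\ell)^{r_\ell}\leq C^jj^{j/2}$.

By stability, each $[\alpha]e^Q$ is a polynomial of the given kind. Each $[\alpha]\cF$ is a polynomial in finitely many of their expectations.
\end{proof}

Let $(w)_n=w(w-1)\cdots(w-n+1)$. A term $u^jz^a\eta^bD(v)$ has order $m=j+a$, and it contributes
\begin{equation}\label{eq:extract}
[v^{g-1-j}]D\cdot\partial_w^b\,(w+m+1-g)_n\big|_{w=0}
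\end{equation}
to $n!\,[u^{g-1}x^n]$. For the terms of $[\alpha]\cF$ that contribute, we have $|m+1-g|\leq g+O(1)$.

Given a real Laurent series $D(v)$, write $\cS D=\sum s_jv^j$ if its coefficients have the asymptotic expansion
\begin{equation}\label{eq:S}
[v^r]D\sim2\re\sum_js_j\frac{(r-1-j)!}{\xi^{\,r+1-j}}\qquad(r\to\infty).
\end{equation}
The complex numbers $s_j$ are unique, as one sees by using both parities of $r$. The series that have such an expansion form a ring, on which $\cS$ is a derivation. Indeed, in the convolution of two such sequences, the terms with both indices at least $J$ have total size $O((2\pi)^{-r}(r+C-J)!)$, with $C$ independent of $J$. The remaining terms give the Leibniz rule. This is the argument of \cite{Borinsky}, with two conjugate exponentials in place of one.

Let $\sigma$ be the substitution $\eta\mapsto\eta+\xi$, with $v$ and $z$ held fixed. We apply $\cS$ to the coefficient of each $z^m\eta^b\alpha$ separately. For the series of Lemma~\ref{lem:shape}, these coefficients lie in $\cD[v^{-1}]$.

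\begin{lem}\label{lem:stokes}
Every element of $\cD$ has an expansion \eqref{eq:S}. For $\phi$ as in Lemma~\ref{lem:shape}, we have $\cS\langle\phi\rangle=\sigma\langle\phi\rangle-\langle\phi\rangle$. Consequently,
\[
\cS\cF=e^\Delta-1,\qquad\text{where }\Delta=\sigma\cF-\cF.
\]
\end{lem}

\begin{proof}
The generating function $Te^{WT}/(e^T-1)$ of the Bernoulli polynomials has its nearest poles at $T=\pm\xi$. Hence
\[
[v^r]\log\Upsilon(W,v)=(r-1)!\Big(2\re\frac{e^{\xi W}-1}{\xi^{\,r+1}}+O\big((3\pi)^{-r}\big)\Big)
\]
for real $W$, and this estimate may be differentiated in $W$. For an integer $a\geq0$, the series $\Upsilon(a,v)$ is a polynomial. The Leibniz rule now gives
\[
\cS\Upsilon(a+w,v)=(e^{\xi w}-1)\Upsilon(a+w,v),
\]
as power series in $w$. In Lemma~\ref{lem:moments}, the variable $\eta$ appears only through the product $z^ae^{w\eta}\Upsilon(a+w,v)$, on which $\cS$ and $\sigma-1$ agree. Both operators are linear over small series. This proves the formula for $\langle\phi\rangle$. Finally, $\cS\cF=\cS\langle e^Q\rangle/\langle e^Q\rangle$.
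\end{proof}

In the rest of the paper we put $t=\log(1+n/g)$.

\begin{prop}\label{prop:asymp}
Suppose that $g\to\infty$ and $t/\log g\to\gamma<\infty$. Let $\alpha$ have positive weight. Suppose every monomial $v^jz^m\eta^b$ of $[\alpha]e^\Delta$ has $j+\gamma m\geq c$, and let $\Phi(v,z,\eta)$ be the sum of the terms for which equality holds. Then, for some $\epsilon>0$,
\[
[\alpha]e_c(\M_{g,n})=\cN\cdot\Big(\re\big((2\pi/\xi)^g\,\Phi(\xi/g,e^{-t},-t)\big)+O(g^{-c-\epsilon})\Big),\qquad\cN=\frac{2(g-2)!\,(1-g)_n}{(2\pi)^g}.
\]
\end{prop}

\begin{proof}
Write $[\alpha]\cF$ as in Lemma~\ref{lem:shape} and use \eqref{eq:extract}. Since $n\leq g^{O(1)}$, all of the falling factorials that occur are at most $g^{O(1)}|(1-g)_n|$ in absolute value for $|w|\leq1$. Also $[v^r]D=O(r!/(2\pi)^r)$ and
\[
\sum_{J\leq j<g}C^jj^{j/2}(g-1-j)!=O\big(g^{-J}(g-1)!\big).
\]
So discarding the powers $u^j$ with $j\geq J$ from the small series costs $O(g^{C'-J}\cN)$, with $C'$ independent of $J$. Truncating each expansion \eqref{eq:S} after $J$ terms costs the same. Take $J$ large.

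What remains is a sum over finitely many monomials of $[\alpha]\cS\cF$, up to a further error of the same size. For each of them we use
\[
\frac{(g-2-j)!}{\xi^{\,g-j}}=\frac{(g-2)!}{\xi^g}\Big(\frac\xi g\Big)^j\big(1+O(g^{-1})\big),\qquad\frac{(w+m+1-g)_n}{(1-g)_n}=e^{-t(m+w)}\big(1+O(g^{-1})\big).
\]
The second estimate is uniform for $|w|\leq1$. As $e^{-t}=g^{-\gamma+o(1)}$ and $t=O(\log g)$, this gives the stated formula for the coefficient of $\cF$. If $n=0$, the extra terms in Proposition~\ref{prop:gf} are $O(C^g\lceil g/2\rceil!)$, by the same bounds and induction on the weight. They are absorbed in the error.
\end{proof}

\section{Non-cancellation of Frobenius eigenvalues}\label{sec:proof}

Here we prove Theorem~\ref{thm:universal}. We first pass to a limit of counterexamples. We then treat separately the cases where $n$ is, or is not, bounded by a power of $g$.

\subsection{A limit of counterexamples}
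Suppose the theorem fails for some pair $(h_0,m_0)$. For each integer $C$, choose $g$, $n$, $q$, and an eigenvalue on $H^*(\Mb_{h_0,m_0})$ that violate it. Fix a nonprincipal ultrafilter on the set of $C$. All limits and estimates in this section are taken along this ultrafilter. Thus $g\geq h_0$ and $g+n\to\infty$.

Let $\WW$ be the group of sequences of $q$-Weil numbers of bounded weight, modulo the ultrafilter. Each of the groups $H^*(\Mb_{h,m})$ and $H_{h,j}$ has dimension independent of $q$, so it has well-defined eigenvalues in $\WW$. By stability, the part of $\cF$ of a given weight involves only finitely many products of such eigenvalues, and the coincidences among them are constant along the ultrafilter. So Section~\ref{sec:gf} applies with $\alpha\in\WW$, and each series $[\alpha]\cF$ is fixed as we pass to the limit.

Let $\cC\subset\WW$ be the subgroup generated by $\sL$ and by the sequences of eigenvalues that survive in $N_{g,n}$. By construction,
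\begin{equation}\label{eq:vanish}
[\sL^i\alpha]\,e_c(\M_{g,n})=0\qquad\text{for every }\alpha\notin\cC\text{ and every fixed }i.
\end{equation}
Call a pair $(h,k)$ \emph{active} if some $H^k(\Mb_{h,m})$ has an eigenvalue outside $\cC$. Active pairs have $h,k\geq1$. Our chosen eigenvalues give an active pair with $h=h_0$. We will derive a contradiction with \eqref{eq:vanish}.

\begin{lem}\label{lem:pure}
Let $h\geq1$, and let $\alpha\notin\cC$ have weight $k$.
\begin{enumerate}
\item If $\alpha$ appears in some $H_{h,j}$, or in $K_h$, then there is an active pair $(h',k')$ with $h'\leq h$ and $k'\leq k$.
\item Suppose there is no active pair with $h'<h$ and $k'\leq k-2$. If $\alpha$ appears in some $H_{h,j}$, then $\deg P_{h,\alpha}$ is the largest such $j$, and the leading coefficient has sign $(-1)^k$. If $P_{h,\alpha}$ is constant, then $[\alpha]K_h$ is a constant multiple of $e^{y_1}$.
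\item If $\alpha$ appears in $H_{h,j}$, then $\sL\alpha$ appears in $H_{h,j+2}$.
\end{enumerate}
Moreover, if $(h,k)$ is minimal among active pairs in the product order, then some eigenvalue of weight $k$ outside $\cC$ appears in some $H_{h,j}$.
\end{lem}

\begin{proof}
Every monomial of positive weight in $\sL$ and the $\psi_d\sV$ is a combination of summands of some $\sV^{\otimes j}(-i)$ with $i+j>0$. So its contribution to $K_h$ involves only eigenvalues on the groups $H_{h,j}$ with $j\geq1$. Part (1) now follows from Lemma~\ref{lem:weights}(1), because $\cC$ is a group containing $\sL$. Likewise, the last assertion follows from Lemma~\ref{lem:weights}(2).

Under the hypothesis of (2), Lemma~\ref{lem:weights}(1) shows that $\alpha$ appears in $H_{h,j}$ only in degree $k$. The coefficient of $\eta^j/j!$ in $F_h$ is the Euler characteristic of $H_{h,j}$, plus those of the $H_{h,j'}$ with $j'>j$, taken with signs, if $h=1$. This gives the degree and the sign. If $P_{h,\alpha}$ is constant, then $\alpha$ appears in no $H_{h,j}$ with $j\geq1$, so the first paragraph gives the claim about $K_h$. Part (3) holds because $\Q_\ell(-1)$ is a summand of $\sV^{\otimes2}$.
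\end{proof}

\subsection{The case where $n$ is bounded by a power of $g$}
Suppose $\log n=O(\log(g+1))$, or $n=0$. Then $g\to\infty$, and $t/\log g$ has a finite limit $\gamma\geq0$. We need the following consequence of the transcendence of $\pi$.

\begin{lem}\label{lem:pi}
If $P\in\Q[\eta]$ is not constant, then $|P(\eta+\xi)-P(\eta)|$ is bounded below by a positive constant for real $\eta$.
\end{lem}

\begin{proof}
It suffices to exclude a real zero, and we may assume $d=\deg P\geq2$. If $\eta$ is a real zero, then complex conjugation shows that $(\eta,\xi)$ is a common zero of the two polynomials $(P(X\pm Y)-P(X))/Y$. Their leading forms are $((X\pm Y)^d-X^d)/Y$. These forms have no common zero other than the origin, because $|X+Y|=|X|=|X-Y|$ forces $Y=0$, and then $X=0$. So the two polynomials have finitely many common zeros, all algebraic. But $\xi$ is transcendental.
\end{proof}

Define the \emph{valuation} of a monomial to be its degree plus $\gamma$ times its order. Put
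\[
\nu(h,k)=h-1+k/2+\gamma h.
\]
Recall that $\cF=\log\langle e^Q\rangle$ is the sum over $s\geq1$ of the $s$th cumulant of $Q$, divided by $s!$. For $s\geq2$, only random monomials contribute. By Lemma~\ref{lem:degree}, every monomial of $\cF$ has nonnegative valuation, and the part of valuation zero is $-\sL\eta^2/2v$. So the part of $\Delta$ of valuation zero is
\begin{equation}\label{eq:Delta0}
\Delta_0=-\xi\sL(\eta+\xi/2)/v.
\end{equation}
We say that a monomial is \emph{outside $\cC$} if its eigenvalue is.

\begin{lem}\label{lem:leading}
The series $\Delta$ has monomials outside $\cC$. Let $\nu_1$ be their least valuation. Then the terms of $\Delta$ outside $\cC$ of valuation $\nu_1$ are the same as those of
\[
\sum_{h\geq1}v^{h-1}z^h\big(F_h(\eta+\xi)-F_h(\eta)\big).
\]
\end{lem}

\begin{proof}
Let $\nu_0$ be the minimum of $\nu(h,k)$ over active pairs. Call the active pairs that attain it \emph{extremal}; they are minimal in the product order. We compute the terms of $\cF$ outside $\cC$ up to valuation $\nu_0+1$.

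By Lemmas~\ref{lem:degree} and~\ref{lem:pure}(1), a monomial of $Q_{h,d}$ outside $\cC$ has valuation at least $\nu_0$. The valuation is at least $\nu_0+1/2$ if the monomial is random, and greater than $\nu_0+1$ if $d\geq2$. The only random term of $Q$ of valuation less than one is $-\sL\eta^2\theta/2v$, which has valuation $1/2$. So the only contributions are $\langle Q_{h,1}\rangle$ and the covariance of $Q_{h,1}$ with this one term. Since the variance of $\theta$ is $-v+O(v^2)$, their leading parts add up to
\[
u^{h-1}\Big(K_h+\frac{\sL\eta^2}2\frac{\partial K_h}{\partial p_1}\Big)\Big|_{p_1=\eta,\ p_2=p_3=\dots=0}.
\]
By \eqref{eq:KF}, this agrees with $v^{h-1}z^hF_h(\eta)$ outside $\cC$, up to valuation $\nu_0+1$. The other terms of $\langle Q_{h,1}\rangle$ carry a further factor of $v$. They matter only in weight $k$ with $(h,k)$ extremal, and then only in valuation $\nu_0+1$.

Suppose $P_{h,\alpha}$ is nonconstant for some extremal $(h,k)$ and some $\alpha\notin\cC$ of weight $k$. Then the lemma holds with $\nu_1=\nu_0$.

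Otherwise, by Lemma~\ref{lem:pure}(2), each such $[\alpha]K_h$ is a multiple of $e^{y_1}$. Since $\langle e^{y_1}\rangle=(1-u)z$ does not involve $\eta$, the other terms do not contribute to $\Delta$. Take an extremal pair $(h,k)$ and an eigenvalue $\alpha$ as in the last assertion of Lemma~\ref{lem:pure}. By parts (2) and (3), the polynomial $P_{h,\sL\alpha}$ has degree at least two. So the lemma holds with $\nu_1\leq\nu(h,k+2)=\nu_0+1$.
\end{proof}

Among the eigenvalues outside $\cC$ that appear in $\Delta$ with valuation $\nu_1$, choose one, $\alpha$, of least weight $k$. For $i\geq0$, the term of valuation $\nu_1$ in $\Delta$ with eigenvalue $\sL^i\alpha$ has coefficient
\[
v^{h_i-1}z^{h_i}\delta_i(\eta),\qquad\delta_i(\eta)=P_{h_i,\sL^i\alpha}(\eta+\xi)-P_{h_i,\sL^i\alpha}(\eta).
\]
Here $h_i$ now denotes the positive integer with $\nu(h_i,k+2i)=\nu_1$, and the term is zero if there is no such integer. In particular it is zero for all $i$ beyond some $I$, while $\delta_0\neq0$.

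The monomials of $e^\Delta$ outside $\cC$ have valuation at least $\nu_1$. Those of valuation $\nu_1$ are obtained by multiplying the corresponding terms of $\Delta$ by $e^{\Delta_0}$. At $v=\xi/g$ and $\eta=-t$, we have $\Delta_0=g\sL(t-\xi/2)$. Apply Proposition~\ref{prop:asymp} to $\sL^i\alpha$, with $c=\nu_1-k/2-i$. Together with \eqref{eq:vanish}, it gives, for each fixed $i$ and some $\epsilon>0$,
\[
[X^i]\re\big(R(X)e^{(t-\xi/2)X}\big)=O(g^{-\epsilon}),
\]
where
\[
R(X)=(2\pi/\xi)^g\sum_{i=0}^I\xi^{h_i-1}(g^\gamma e^{-t})^{h_i}\delta_i(-t)X^i.
\]
Since $t=O(\log g)$, we may multiply by the real series $e^{-tX}$. So each coefficient of $\re(R(X)e^{-\xi X/2})$ is bounded by a negative power of $g$.

The real-linear map $R\mapsto\re(Re^{-\xi X/2})$ is injective on complex polynomials of degree at most $I$, because $e^{\xi X}$ is not a rational function. It remains injective after truncation to finitely many coefficients. Hence $R(0)=O(g^{-\epsilon})$ for some $\epsilon>0$. On the other hand, $g^\gamma e^{-t}=g^{o(1)}$, so Lemma~\ref{lem:pi} gives $|R(0)|\geq g^{-o(1)}$. This is a contradiction.

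\subsection{The case where $n$ exceeds every power of $g$}
Suppose now that $\log n/\log(g+1)\to\infty$. This includes the case of bounded genus. Then $t\to\infty$, and both $g$ and $t$ are $n^{o(1)}$.

Choose an active pair $(h,k)$, with $h$ least and then $k$ least, and put $r=g-h\geq0$. Take $\alpha$ as in the last assertion of Lemma~\ref{lem:pure}. Write $P_i=P_{h,\sL^i\alpha}$ and $d_i=\deg P_i$. By that lemma, $P_i=0$ for $i<0$. For $i\geq0$, the leading coefficient of $P_i$ has sign $(-1)^k$, and
\begin{equation}\label{eq:degrees}
0\leq d_i\leq k+2i,\qquad d_{i+1}\geq d_i+2.
\end{equation}

\subsubsection{The main term}
By Lemmas~\ref{lem:degree} and~\ref{lem:pure}(1), every monomial of $Q$ has nonnegative order, and those outside $\cC$ have order at least $h$. Put $y=\eta+\theta$. The terms of $Q$ outside $\cC$ of order $h$ are those of $u^{h-1}\int_h(1+\sL y)^{\sN/\sL}$. The part of $Q$ of order zero is the sum of
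\[
Q^0=\frac1u\Big(\frac{(1+\sL y)^{1+1/\sL}}{1-\sL^2}-e^y-\frac{\sL zy}{1-\sL}\Big)
\]
and terms that do not involve $\theta$. By independence, the terms of $\cF$ outside $\cC$ of order $h$ are those of $u^{h-1}\int_hM(\sN)$, where
\[
M(W)=\big\langle(1+\sL y)^{W/\sL}e^{Q^0}\big\rangle\big/\big\langle e^{Q^0}\big\rangle.
\]

The identity $\Upsilon(W+1,v)=(1-Wv)\Upsilon(W,v)$ says that $\langle\phi'(y)+u^{-1}(e^y-z)\phi(y)\rangle=0$. Taking $\phi=(1+\sL y)^{W/\sL}e^{Q^0}$, we obtain
\[
M(W+1)=zM(W)-u(1-\sL)\,W\,M(W-\sL),\qquad M(0)=1.
\]
The coefficients of $z^{-W}M(W)$ in $\sL$ and $v$ are polynomials in $W$ and $\eta$, and this recursion determines them one at a time. Its solution is
\begin{equation}\label{eq:M}
M(W)=\sum_{j\geq0}u^jc_j(W,\sL)\,z^{W-j(1+\sL)}.
\end{equation}
Here $c_0=1$, and for $j\geq1$ the polynomial $c_j$ is defined by $c_j(0,\sL)=0$ and
\[
c_j(W+1,\sL)-c_j(W,\sL)=-(1-\sL)\,W\,c_{j-1}(W-\sL,\sL).
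\]
In particular $c_j(1,\sL)=0$ for $j\geq1$, and $c_j(W,0)=[v^j]\Upsilon(W,v)$.

The terms of higher order are negligible. Indeed, on the circle $|w|=1/\log n$, the falling factorial in \eqref{eq:extract} has size $n^{o(1)}(n+r-2)!/r!$ when $m=h$. Each increase of $m$ by one multiplies it by $O(g/n)$. The coefficients that multiply these falling factorials have total size at most $n^{o(1)}r!/(2\pi)^r$, by Lemmas~\ref{lem:shape} and~\ref{lem:stokes}. Put $\cN'=(n+r-2)!/(2\pi)^r$. Cauchy's estimate and \eqref{eq:vanish} now give, for each fixed $i$,
\begin{equation}\label{eq:mainterm}
[\sL^i\alpha]\int_hc_r(\sN,\sL)\,\big(\sN-r(1+\sL)\big)_n=O\big(n^{-1+o(1)}\cN'\big).
\end{equation}

\begin{lem}\label{lem:chi}
There is a factorization
\[
c_r(1+w,\sL)\,\big(1+w-r(1+\sL)\big)_n=\pm n^{o(1)}\cN'\cdot U(\sL)\cdot we^{-tw}\sum_{a,b\geq0}\chi_{ab}w^a\sL^b,
\]
where $U(0)=1$, each coefficient of $U$ is at most $n^{o(1)}$ in size, and $\chi_{ab}=O(g^b)$. If $r$ is even, then $\chi_{00}=1$. If $r$ is odd, then $\chi_{00}=0$ and $\chi_{10}=1$, and moreover $\chi_{01}\sim-g$ when $g\to\infty$.
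\end{lem}

\begin{proof}
The falling factorial is the product of the factors $w-r\sL-j$ for $r-1\leq j\leq n+r-2$. The factors with $j\geq1$ multiply to
\[
\pm\prod j\cdot\prod\Big(1+\frac{r\sL}j\Big)\cdot\prod\Big(1-\frac w{j+r\sL}\Big).
\]
We take the second product as $U(\sL)$. Taking logarithms shows that the third is $e^{-tw}$ times a series that equals $1$ at $w=0$ and has each coefficient $O(1)$.

For $r=0$ the remaining factors are $w(1+w)$. For $r=1$ they are $w-\sL$ and $c_1=-(1-\sL)w(1+w)/2$. This proves the lemma in these two cases.

Let $r\geq2$. Then $c_r(1+w,\sL)$ is divisible by $w$. By \eqref{eq:Ups}, the lowest term of $c_r(1+w,0)$ is
\[
-\frac{B_r(1)}r\,w\quad(r\text{ even}),\qquad-\frac{(r-2)B_{r-1}(1)}{2(r-1)}\,w^2\quad(r\text{ odd}).
\]
Both are nonzero, which proves the lemma for bounded $r$.

For $r\to\infty$, apply Lemma~\ref{lem:stokes} to the numerator and denominator of $M(1+w)$, expanded in $w$ and $\sL$. The quotient rule gives
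\[
\cS M(1+w)=\frac{\sigma\langle e^{Q^0}\rangle}{\langle e^{Q^0}\rangle}\,\big(\sigma M(1+w)-M(1+w)\big).
\]
The first factor is $e^{\Delta_0}$, with $\Delta_0$ as in \eqref{eq:Delta0}, plus terms of positive degree. Now set $z=1$ and $\eta=0$. By \eqref{eq:M}, the second factor becomes $e^{\xi w}-1+O(v)$. So \eqref{eq:S} shows that the coefficient of $w^a\sL^b$ in $c_r(1+w,\sL)$ is
\[
\frac{2(r-1)!}{(2\pi)^{r+1}}\Big([w^a\sL^b]\re\big((2\pi/\xi)^{r+1}(e^{\xi w}-1)e^{-r\xi\sL/2}\big)+O(r^{b-1})\Big).
\]
The real part begins with $\pm2\pi w$ for even $r$, and with $\pm2\pi^2w(w-r\sL)$ for odd $r$. Since $r\sim g$, the lemma follows.
\end{proof}

\subsubsection{The contradiction}
Substitute $w=\sL-\sV$ in Lemma~\ref{lem:chi}, and note that $\int_hw^{a+1}e^{-tw}=F_h^{(a+1)}(-t)$. Dividing \eqref{eq:mainterm} by the scalar and by $U(\sL)$, we obtain for each fixed $i\geq0$
\begin{equation}\label{eq:Ei}
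\sum_{a\geq0}\sum_{b=0}^i\chi_{ab}\,P_{i-b}^{(a+1)}(-t)=o(1).
\end{equation}

First take the least $i$ with $d_i\geq1$. By \eqref{eq:degrees}, either $i=0$, or $i=1$ and $d_1\geq2$. Only $b=0$ contributes to \eqref{eq:Ei}. If $r$ is even, the left side is asymptotic to $P_i'(-t)$. If $r$ is odd and $d_i\geq2$, it is asymptotic to $P_i''(-t)$. Neither tends to zero. So $r$ is odd and $d_0=1$.

In this remaining case, we claim that
\begin{equation}\label{eq:chain}
P_{i+1}''(-t)\sim g\,P_i'(-t)\qquad\text{for all }i\geq0.
\end{equation}
For $i=0$, equation \eqref{eq:Ei} with index $1$ reads
\[
(1+o(1))P_1''(-t)+\chi_{01}P_0'=o(1).
\]
As $d_1\geq3$, the number $\chi_{01}$ is unbounded. Hence $g\to\infty$ and $\chi_{01}\sim-g$, which gives the claim. Now suppose it holds for all indices $j<i$. Then $|P_{j+1}'(-t)|$ is comparable to $gt\,|P_j'(-t)|$ for those $j$. So, in \eqref{eq:Ei} with index $i+1$, every term with $b\geq1$ other than $\chi_{01}P_i'(-t)$ is $O(g|P_i'(-t)|/t)$. The terms with $b=0$ add up to $(1+o(1))P_{i+1}''(-t)$. This proves \eqref{eq:chain}.

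The two sides of \eqref{eq:chain} have signs $(-1)^{k+d_{i+1}}$ and $(-1)^{k+d_i-1}$. So $d_{i+1}-d_i$ is odd, and hence at least $3$, for every $i$. This contradicts the bound $d_i\leq k+2i$ in \eqref{eq:degrees}, and completes the proof of Theorem~\ref{thm:universal}. \qed

\section{Hecke roots at a fixed prime}\label{sec:hecke}

We now prove Proposition~\ref{prop:hecke}. Suppose the group $\Gamma$ generated by the Hecke roots at $p$ has finite rank. We will show that the eigenvalues of $U_p$ are then exponential functions of the weight, with finitely many exponents, and that the trace formula forbids this. The idea that a $p$-adic family of eigenvalues lying in a small field must be an exponential goes back to Hida's work on ordinary families \cite{Hida}.

\subsection{Reduction to a finitely generated group}
Choose a number field $K$ containing a subgroup of $\Gamma$ of full rank. Each Hecke root $\alpha$ has a power in $K$. So each conjugate of $\alpha$ over $K$ has the form $\zeta\alpha$, with $\zeta$ a root of unity, and is itself a Hecke root.

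For a prime $\ell\neq p$, level one eigenforms have only finitely many systems of eigenvalues modulo $\ell$ \cite{Jochnowitz}. Hence the Hecke roots have finitely many reductions at a fixed place above $\ell$, all nonzero. This bounds the prime-to-$\ell$ part of the order of $\zeta$. Using two primes $\ell$ bounds the order itself. So a fixed power of every Hecke root is a $p$-unit of $K$, and $\Gamma$ is finitely generated. Enlarge $K$ so that it contains $\Gamma$, and embed $K$ in $\CC_p$.

\subsection{Families of eigenvalues}
Call a positive integer \emph{admissible} if it is divisible by $2(p-1)$. We use two facts, both recalled in \cite{BP}.

First, by Coleman \cite{Coleman96,Coleman97}, there is a $p$-adic analytic function $\cP(k,T)$, defined for $|k|\leq1$ and entire in $T$, with $\cP(k,0)=1$. For admissible $k$ it is the characteristic series of $U_p$ on overconvergent cusp forms of tame level one and weight $k$. For such $k>2$, its reciprocal roots of valuation less than $(k-2)/2$ are Hecke roots of modular weight $k$. Indeed, they are classical, and forms that are new at $p$ have slope $(k-2)/2$.

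Second, by Koike \cite{Koike}, the sum of the $s$th powers of all the reciprocal roots is
\begin{equation}\label{eq:koike}
\tr U_p^s=-1-\sum_{\substack{1\leq a<2p^{s/2}\\ p\nmid a}}\frac{H(4p^s-a^2)}{\rho_a^2-p^s}\exp(k\log_p\rho_a).
\end{equation}
Here $\rho_a$ is the $p$-adic unit root of $X^2-aX+p^s$, and the Hurwitz class number $H(4p^s-a^2)$ is positive.

A \emph{branch} is a nonvanishing analytic function $b(k)$, on a disc around a point of $\Z_p$, such that $\cP(k,b(k)^{-1})=0$.

\begin{lem}\label{lem:branch}
There are an admissible integer $M_0$ and a finite set $\Lambda\subset\CC_p$ with the following property. Near its center $k_0$, every branch equals $b(k_0)\exp(\lambda(k-k_0))$ for some $\lambda\in\Lambda$, and this series converges for $|k-k_0|\leq|M_0|$.
\end{lem}

\begin{proof}
Shrink the disc so that $b(k)/b(k_0)\equiv1\pmod{p^2}$. Admissible integers are dense in $\Z_p$, so we can choose admissible $k_1$ and $M$ such that the disc contains $|k-k_1|\leq|M|$. Take $k_1$ so large that $b(k_1+Mj)$ is a Hecke root for every integer $j\geq0$.

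The elements of $\Gamma$ congruent to $1$ modulo $p^2$ form a free abelian group, say with basis $\gamma_1,\dots,\gamma_m$. So we can write
\[
\varphi(j):=\log_p\frac{b(k_1+Mj)}{b(k_1)}=\sum_in_i(j)\log_p\gamma_i,\qquad n_i(j)\in\Z.
\]
A Hecke root of modular weight $k$ has logarithmic height $O(k)$, so $n_i(j)=O(j)$. The theory of linear forms in $p$-adic logarithms \cite{Yu} provides a constant $C$ such that
\[
\Big|\sum_in_i\log_p\gamma_i\Big|\geq(2+\max|n_i|)^{-C}
\]
for all integers $n_i$, not all zero.

Fix integers $e>C$ and $j\geq0$. Since $\varphi$ is analytic, its $e$th finite difference at $j$ with step $p^s$ has absolute value $O(p^{-se})$. This difference is also a linear form in the $\log_p\gamma_i$ with integer coefficients $O(p^s)$. It therefore vanishes for large $s$, and so $\varphi^{(e)}(j)=0$. Thus $\varphi$ is a polynomial. The $\log_p\gamma_i$ are linearly independent over $\Q$, so each $n_i(j)$ is a polynomial too, and it is linear because it is $O(j)$. Hence $b(k)=b(k_1)\exp(\lambda(k-k_1))$ for some $\lambda$.

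Next we bound $\lambda$. Choose a root of unity $\zeta\notin\Gamma$ of $p$-power order. Suppose $|\lambda|$ exceeds the supremum of $|\log_p(1+X)|$ on the disc $|X|\leq|\zeta-1|$. Then
\[
\cP\Big(k_1+\frac{\log_p(1+X)}\lambda,\ \frac1{b(k_1)(1+X)}\Big)
\]
is analytic on that disc and vanishes near $X=0$. So it vanishes at $X=\zeta-1$. This makes $\zeta b(k_1)$ a reciprocal root in weight $k_1$, of the same valuation as $b(k_1)$. It is therefore a Hecke root, contradicting $\zeta\notin\Gamma$.

So $|\lambda|$ is bounded independently of the branch, and we can choose an admissible $M_0$ with $|\lambda M_0|\leq|p|^2$ for all branches. Then the exponential converges, and is still a branch, for $|k-k_1|\leq|M_0|$. Put $\delta=\exp(\lambda M_0)$. For every $j\geq0$, the number $b(k_1)\delta^j$ is a Hecke root of modular weight $k_1+jM_0$. Hence $\delta$ is an algebraic integer in $K$, all of whose conjugates have absolute value $p^{M_0/2}$. There are finitely many such $\delta$, and so finitely many $\lambda$.
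\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hecke}]
Over the disc $|k|\leq|M_0|$ in $\CC_p$, the series $\cP$ is a convergent product of irreducible series that are entire in $T$ and have constant term $1$ \cite[Section~4.2]{Conrad}. Each irreducible factor has a simple zero above all but countably many $k$, and so above some $k_0\in M_0\Z_p$. By the implicit function theorem, it vanishes along a branch. By Lemma~\ref{lem:branch} and irreducibility, the factor is $1-c\exp(\lambda k)T$ for some $\lambda\in\Lambda$ and some constant $c$. It follows that, for every $s$, the function $\tr U_p^s$ is a linear combination of at most $|\Lambda|$ exponential functions of $k$.

Compare this with \eqref{eq:koike}. If $\log_p\rho_a=\log_p\rho_{a'}$, then $\rho_a$ and $\rho_{a'}$ have a common power. That power is a $p$-adic unit whose norm is a positive power of $p$, so it is irrational. Hence $\rho_a$ and $\rho_{a'}$ generate the same imaginary quadratic field. Unless this field is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$, we get $\rho_a=\pm\rho_{a'}$, and so $a=a'$. Each of these two fields contains at most six of the $\rho_a$, since they all generate the same ideal. So the number of distinct exponentials with nonzero coefficient in \eqref{eq:koike} tends to infinity with $s$. This is a contradiction.
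\end{proof}

\subsection{Outlook}
Two questions remain open here. First, the constant in Theorem~\ref{thm:universal} is independent of $q$, but the exceptional set in Theorem~\ref{thm:main} may depend on $q$. A bound on the weights needed in Proposition~\ref{prop:hecke} that is uniform in $p$ would remove this dependence. Second, the proof of Corollary~\ref{cor:modular} uses only that $\mathrm{Sp}_4$ has no nontrivial representation of dimension two. If the Galois representations on $H^*(\Mb_{h,m})$ have monodromy groups with simple factors of unbounded rank, the same proof shows that representations of bounded dimension can express $N_{g,0}$ for only finitely many $g$. We do not know whether this hypothesis holds.

\end{document}
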